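\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\hfill$\diamond$\medskip}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ins}{\mathbf{1}_{\cN=0}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\tY}{\widetilde{Y}}

\begin{document}

\begin{center}
{\large\bf Exponentially accurate asymptotic expansion of $\beta$ matrix models\\[2pt]
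with real or complex potentials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}

We prove that the $1/N$ expansion of $\beta$ matrix models with an analytic,
offcritical potential has a remainder of size $C^K K!\,N^{-K}$ at order $K$,
uniformly in $K$, in $N$ and in the number of points of the correlators.
Truncation at an order proportional to $N$ therefore gives the free energy and
the correlators up to an exponentially small error. Neither the factorial nor
the exponential scale can be improved. The result holds for every $\beta>0$, for
soft and hard edges, for one or several cuts, and for complex potentials on
S-curves. It is uniform in a complex neighborhood of the potential, where the
partition function is shown to have no zero. The proof combines a change of
variables, the loop equations of the classical ensembles at complex values of
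$N$, and interpolation in $N$.

\section{Introduction}

\subsection{Definitions}\label{sec:def}

Let $\beta>0$. We consider a contour
$\cC=\cC_1\cup\dots\cup\cC_m\subset\mathbb C$ made of arcs at positive distance
from each other. Each $\cC_a$ is the image of a closed interval $B_a$, possibly
unbounded, by a bi-Lipschitz map $\gamma$ of class $C^1$. For
$\bN=(N_1,\dots,N_m)$ and $N=\sum_aN_a$, the partition function is
\begin{equation}\label{eq:Z}
Z_{\bN}[V]=\int_{\cC_1^{N_1}\times\dots\times\cC_m^{N_m}}
\prod_{1\le i<j\le N}(z_j-z_i)^\beta\,\prod_{i=1}^N e^{-\frac{N\beta}2V(z_i)}\,\dd z_i .
\end{equation}
To define the powers, we order the points of $\cC$ by the label of their arc and
then along the arc, we fix a continuous determination of $\ln(z'-z)$ on
$\{z<z'\}$, and we write each pair in increasing order. When $m=1$ and
$\cC=[b_-,b_+]$ is a real interval, the factor is $|z_i-z_j|^\beta$ and we
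recover the model of Borot and Guionnet \cite{BG13}. The correlators are defined
for $\xi_i\notin\cC$ by
\[
W_n(\xi_1,\dots,\xi_n)=\partial_{u_1}\cdots\partial_{u_n}
\ln Z_{\bN}\Big[V-\frac2{\beta N}\sum_{i=1}^n\frac{u_i}{\xi_i-\bullet}\Big]\Big|_{u=0}.
\]
We fix positive filling fractions
$\epsilon_\star=(\epsilon_{\star,1},\dots,\epsilon_{\star,m})$ of sum $1$. For
$V$ continuous and confining, the equilibrium measure $\mu_{\rm eq}$ is the
unique minimizer of
\[
\mathcal E[\mu]=\int\re V\,\dd\mu-\iint\ln|z-z'|\,\dd\mu(z)\dd\mu(z')
\]
among the positive measures on $\cC$ such that $\mu(\cC_a)=\epsilon_{\star,a}$.
An endpoint of its support is a hard edge if it is an endpoint of $\cC$, and a
soft edge otherwise.

\subsection{Main results}

\begin{hypothesis}\label{hyp}\mbox{}
\begin{itemize}
\item (Regularity) $V:\cC\to\mathbb C$ is continuous.
\item (Confinement) If $\cC$ is unbounded,
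$\liminf_{z\to\infty}\frac{\re V(z)}{2\ln|z|}>1$ along $\cC$.
\item (One cut per arc) The support of $\mu_{\rm eq}$ in $\cC_a$ is a compact arc
$\mathsf S_a$.
\item (Control of large deviations) On $\cC_a$, the function
$\mathcal J(z)=\frac12\re V(z)-\int\ln|z-\xi|\,\dd\mu_{\rm eq}(\xi)$ is minimal
exactly on $\mathsf S_a$.
\item (Analyticity) Near $\mathsf S_a$, the map $\gamma$ is real-analytic and $V$
extends holomorphically.
\item (Offcriticality) There is a function $S_a$, holomorphic and without zero
near $\mathsf S_a$, such that
\[
y(z):=\frac{V'(z)}2-\int\frac{\dd\mu_{\rm eq}(\xi)}{z-\xi}
=S_a(z)\sqrt{\frac{\prod_{\alpha\ \rm soft}(z-\alpha)}{\prod_{\alpha\ \rm hard}(z-\alpha)}},
\]
where $\alpha$ runs over the two edges of $\mathsf S_a$ and the root is cut along
$\mathsf S_a$.
\end{itemize}
\end{hypothesis}

For a real potential on a real interval, these are the assumptions of
\cite{BG13}. For a complex potential, the last item also expresses that $\cC$ is
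an S-curve.

\begin{theorem}\label{th:W}
Assume Hyp.~\ref{hyp} and let $d>0$. There exist $\delta,C>0$ and functions
$W_n^{\{k\}}$ independent of $N$ with the following property. If $N\ge1/\delta$
and $|\bN/N-\epsilon_\star|<\delta$, then for all $n\ge1$, all $K\ge n-2$ and all
$\xi_1,\dots,\xi_n$ at distance at least $d$ from $\cC$,
\[
\Big|W_n(\xi_1,\dots,\xi_n)-\sum_{k=n-2}^{K-1}N^{-k}\,W_n^{\{k\}}(\xi_1,\dots,\xi_n;\bN/N)\Big|
\le C^{K+3}\;\frac{n!\,(K+2-n)!}{N^{K}} .
\]
In particular, $|W_n|\le C^{n+1}\,n!\,N^{2-n}$.
\end{theorem}

This follows from a statement on the partition function. Let $\Omega$ be a
bounded open neighborhood of the support on which $V$ is holomorphic and bounded.
Let $\mathcal T$ be the Banach space of bounded Borel functions
$t:\cC\cup\Omega\to\mathbb C$ which are holomorphic in $\Omega$, with the sup
norm. We denote by $\Theta_\delta$ the set of pairs
$\theta=(t,\epsilon)\in\mathcal T\times\mathbb C^m$ such that
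$\sum_a\epsilon_a=1$, $\|t\|<\delta$ and
$|\epsilon-\epsilon_\star|:=\max_a|\epsilon_a-\epsilon_{\star,a}|<\delta$. Its
center is $\theta_\star=(0,\epsilon_\star)$.

\begin{theorem}\label{th:Z}
Assume Hyp.~\ref{hyp}. There exist $\delta,C>0$ and holomorphic functions
$F^{\{k\}}$ on $\Theta_\delta$, with $|F^{\{k\}}|\le C^{k+3}(k+2)!$, such that
for $N\ge1/\delta$, $\theta=(t,\bN/N)\in\Theta_\delta$ and all $K\ge-2$,
\[
Z_{\bN}[V+t]=Z^0_{\bN}\,\exp\Big(\sum_{k=-2}^{K-1}N^{-k}F^{\{k\}}(\theta)+R_{\bN,K}(t)\Big),
\qquad |R_{\bN,K}(t)|\le C^{K+3}\,\frac{(K+2)!}{N^{K}},
\]
with $R_{\bN,K}$ holomorphic in $t$. In particular $Z_{\bN}[V+t]\ne0$, and for
$K+2=\lfloor N/(eC)\rfloor$ the remainder is $O(e^{-cN})$ for some $c>0$.
\end{theorem}

The prefactor $Z^0_{\bN}$ is a product of Selberg integrals of Hermite, Laguerre
or Jacobi type, given in \S~\ref{sec:ref}. Since the theorem is uniform in $t$,
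it applies to $N$-dependent potentials $V+t_N$ with $\|t_N\|\to0$, which include
those allowed in \cite{BG13}. The filling fractions can also be left free.

\begin{corollary}\label{cor:multi}
Let $Z_N$ be the partition function of a real potential on $[b_-,b_+]$ which
satisfies Hyp.~\ref{hyp}, except that the support consists of $m$ disjoint
segments $\mathsf S_a$. Set $\epsilon_{\star,a}=\mu_{\rm eq}(\mathsf S_a)$, and
define $F^{\{k\}}$ using disjoint compact intervals $\cC_a$ which are
neighborhoods of the $\mathsf S_a$ in $[b_-,b_+]$. There exist
$\delta,c,c_1>0$ such that
\[
Z_N=\big(1+O(e^{-cN})\big)\sum_{|\bN/N-\epsilon_\star|<\delta}\frac{N!}{\prod_aN_a!}\,Z^0_{\bN}\,
\exp\Big(\sum_{-2\le k\le c_1N}N^{-k}F^{\{k\}}(0,\bN/N)\Big).
\]
\end{corollary}

These estimates are optimal up to the values of the constants.

\begin{proposition}\label{prop:opt}
Assume Hyp.~\ref{hyp} with $m=1$, $\cC=[b_-,b_+]$, $V$ real, and two soft edges
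$\alpha_-<\alpha_+$.
\begin{itemize}
\item[$(i)$] For every $\delta'\in\,]0,\delta]$, we have
$\limsup_{k\to\infty}\big(\sup_{\Theta_{\delta'}}|F^{\{k\}}|/k!\big)^{1/k}>0$.
\item[$(ii)$] If $\alpha_+<b'<b_+$, the models on $[b_-,b_+]$ and on $[b_-,b']$
have the same coefficients $F^{\{k\}}(\theta_\star)$, while their free energies
differ by at least $e^{-CN}$ for $N$ large. Hence no summation of the series can
have a superexponentially small error in both models.
\end{itemize}
\end{proposition}

\subsubsection{Commentary}

For real one-cut potentials, the expansion to each fixed order is due to
Albeverio, Pastur and Shcherbina \cite{APS} and to Ercolani and McLaughlin
\cite{EM} when $\beta=2$. It was proved for all $\beta$ in \cite{BG13}, building
on Johansson's work \cite{Joh}. Its coefficients are computed by the recursion of
Chekhov and Eynard \cite{CE}. The multi-cut regime was treated in
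\cite{Shc13,BG24}, and more general interactions in \cite{BGK}. In these results
$n$ and $K$ are fixed as $N\to\infty$, and the lack of uniformity is pointed out
in \cite{BG13}. In the multi-cut regime, the theta function of \cite{BG24} arises
when the summand of Corollary~\ref{cor:multi} is expanded around
$\epsilon_\star$.

Borot, Eynard and Giacchetto \cite{BEG} proved that the coefficients of the
topological recursion on a regular spectral curve grow at most factorially. In
our setting this corresponds to $\beta=2$ and soft edges, and it concerns the
coefficients only. Theorems~\ref{th:W} and \ref{th:Z} bound the remainder of the
convergent integral, for all $\beta$ and both types of edges.

The extension to complex potentials was posed as a problem in \cite{BG13}.
Guionnet, Kozlowski and Little \cite{GKL} obtained the expansion to each fixed
order when $\beta$ is an even integer, $V$ is a polynomial, and there is one cut
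with soft edges. Here $\beta>0$ is arbitrary, $V$ need only be analytic near the
support, and several cuts with fixed filling fractions are allowed.

The proof borrows several ideas. The reduction to a classical ensemble by a
change of variables, and the positivity in Lemma~\ref{lem:pos}, are due for real
potentials to Shcherbina \cite{Shc14}; see also \cite{BFG}. Loop equations were
used to obtain Gaussian tails by Bourgade, Mody and Pain \cite{BMP}. The
non-vanishing of the leading order rests on a Gaussian limit, as in \cite{GKL}.
Controlling a function of $1/N$ through its values at integer $N$ is the
polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV,CGV},
applied to multi-trace statistics of the classical matrix ensembles in \cite{CN}.
What we add is a decomposition of the whole Boltzmann weight into polynomials of
degree $O(D)$ whose expectations are exponentially small in $D$ on a complex disk
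$|1/N|<c/D$.

Our constants are not explicit. We do not identify the best rate $c$, which is
expected to be governed by instanton actions. We do not prove Borel summability,
and critical potentials are not covered.

\subsection*{Outline of the article}

Section~\ref{sec:change} expresses $Z_{\bN}[V+t]$ through the exponential of a
quadratic statistic of the classical ensembles. Section~\ref{sec:apriori} gives a
priori bounds on this exponential, and Section~\ref{sec:exp} expands its
expectation. The main results are deduced in Section~\ref{sec:final}. Throughout,
$C$ and $c$ are positive constants which may change from line to line. They do
not depend on $\bN$, on $\theta$, or on the indices $j,k,n,D,K$. The number
$\delta$ is decreased finitely many times, and we always assume $N\ge1/\delta$.

\section{Change of variables}\label{sec:change}

\subsection{The reference ensembles}\label{sec:ref}

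To each cut we attach the classical ensemble on an interval $B^0_a$, with
potential $V^0_a$, whose equilibrium measure $\mu^0_a$ has support $[-1,1]$ and
the same types of edges:
\[
\begin{array}{l|c|c|c|c}
\text{hard edges}&B^0&V^0&\dd\mu^0/\dd x&L\\ \hline
\text{none}&\mathbb R&2x^2&\frac2\pi\sqrt{1-x^2}&\frac14\\[3pt]
\tau\in\{\pm1\}\text{ only}&\{\tau x\le1\}&-2\tau x&\frac1\pi\sqrt{\frac{1+\tau x}{1-\tau x}}&\frac12(1-\tau x)\\[5pt]
\text{both}&[-1,1]&0&\frac1{\pi\sqrt{1-x^2}}&\frac12(1-x^2)
\end{array}
\]
Each of them satisfies Hyp.~\ref{hyp}. We write
\[
Z^0_{\bN}=\prod_{a=1}^m\int_{(B_a^0)^{N_a}}\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\frac{N_a\beta}2V^0_a(x_i)}\dd x_i
=\int e^{H^0}\dd x,
\]
and $\PP^0$, $\E^0$ refer to the corresponding product probability measure.

Let $T_k$ and $U_k$ be the Chebyshev polynomials, and put $h_k=LU_{k-1}$ for
$k\ge1$. This polynomial vanishes at the hard edges. We set
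$\partial h(x,y)=\frac{h(x)-h(y)}{x-y}$ and
$\Xi h=(V^0)'h-2\int\partial h(\bullet,y)\,\dd\mu^0(y)$. On $]-1,1[$ we have
$(V^0)'(x)=2\,{\rm p.v.}\!\int\frac{\dd\mu^0(y)}{x-y}$ and
$L\,\dd\mu^0=\frac1{2\pi}\sqrt{1-x^2}\,\dd x$. The Hilbert transform of
$U_{k-1}\sqrt{1-x^2}$, the orthogonality of the $U_k$, and symmetrization give
respectively
\begin{equation}\label{eq:cheb}
\Xi h_k=T_k,\qquad \mu^0(h_kT_j')=\frac k4\,\delta_{jk},\qquad
\mu^0\big((V^0)'h_k\big)=(\mu^0\otimes\mu^0)(\partial h_k).
\end{equation}
For a signed measure $X$ of mass zero, $(X\otimes X)(\partial h_k)$ is a quadratic
form $q_k$ in the variables $p_i=X(T_i)$, $i\ge1$. We have
$\partial U_{k-1}=2\sum_{i+j=k-2}U_i\otimes U_j$, and $U_i$ is a combination of
$T_0,\dots,T_i$ with coefficients in $[0,2]$. Since $\deg L\le2$, it follows that
\begin{equation}\label{eq:q}
q_k=\sum_{i+j\le k}q_{k;ij}\,p_ip_j,\qquad |q_{k;ij}|\le C(k+1-i-j).
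\end{equation}

We regard $B=\bigsqcup_aB_a$ and $I=\bigsqcup_a[-1,1]$ as disjoint unions, and we
put $\mu^\epsilon=\sum_a\epsilon_a\mu^0_a$. A Chebyshev index is then a pair
$(a,k)$, abbreviated to $k$. The functions $T_k$ and $h_k$ are zero outside the
$a$-th component, $\delta_{jk}$ compares pairs, and in numerical expressions $k$
stands for the integer. Sums over indices run over $k\ge1$.

\subsection{Transport of the equilibrium measure}

\begin{lemma}\label{lem:transport}
The parametrization can be chosen so that $[-1,1]\subseteq B_a\subseteq B_a^0$
and so that $\gamma$ coincides near $I$ with a function $\zeta$ which is
holomorphic and injective in a complex neighborhood of $I$ and sends
$\mu^{\epsilon_\star}$ to $\mu_{\rm eq}$.
\end{lemma}

\begin{proof}
By Plemelj's formula, $\dd\mu_{\rm eq}=y_+(z)\dd z/(i\pi)$ on $\mathsf S_a$. In an
analytic parametrization of $\mathsf S_a$ by $[-1,1]$, offcriticality shows that
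$\mu_{\rm eq}/\epsilon_{\star,a}$ is $\mu_a^0$ multiplied by a function which is
analytic and positive on $[-1,1]$. The increasing map which transports $\mu^0_a$
to this measure is analytic with positive derivative in $]-1,1[$. At distance $u$
from an edge, the mass between the point and the edge has, for both measures, the
form $(u\,f(u))^{\nu}$ with $f$ analytic and $f(0)>0$. The exponent is the same:
$\nu=3/2$ at a soft edge and $\nu=1/2$ at a hard edge. So the map extends
analytically across the edges with positive derivative. We extend it to a $C^1$
diffeomorphism which is affine far from $I$, and we compose with the initial
parametrization.
\end{proof}

Let $G$ be the continuous symmetric kernel on $B\times B$ given by
\[
G(x,y)=\ln\frac{\gamma(y)-\gamma(x)}{y-x}\quad(x,y\in B_a),\qquad
G(x,y)=\ln\big(\gamma(y)-\gamma(x)\big)\quad(x\in B_a,\ y\in B_b,\ a<b),
\]
with the determination of \S~\ref{sec:def}. The relation $y_++y_-=0$ on
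$\mathsf S_a$ reads $V'(z)=2\,{\rm p.v.}\!\int\frac{\dd\mu_{\rm eq}(\xi)}{z-\xi}$.
In the new variable, it becomes
\begin{equation}\label{eq:transport}
(V\circ\zeta)'(x)=\epsilon_{\star,a}(V^0_a)'(x)+2\int\partial_xG(x,y)\,\dd\mu^{\epsilon_\star}(y)
\end{equation}
on the $a$-th component of $I$, and then near it by analytic continuation.

Let $E_j$ be the disjoint union of $m$ copies of the open ellipse with foci
$\pm1$ and sum of semi-axes $\varrho^j$. We fix $\varrho>1$ so close to $1$ that
$\zeta$ is holomorphic and injective near $\overline E_6$ with values in $\Omega$,
and $\gamma=\zeta$ on $B\cap E_6=B^0\cap E_6$. Then $G$ extends holomorphically to
$E_6\times E_6$. Let $G_{jk}$ be its coefficient on $T_j\otimes T_k$. The
symmetric matrix $\mathsf K_{jk}=\frac12\sqrt{jk}\,G_{jk}$ has exponentially
decaying entries.

\begin{lemma}\label{lem:pos}
There exists $\kappa>0$ such that $\re\mathsf K\le1-2\kappa$ on $\ell^2$.
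\end{lemma}

\begin{proof}
The operator $\re\mathsf K$ is real, symmetric and compact. Otherwise it would
have a real eigenvector $v\ne0$ with eigenvalue at least $1$, and the entries of
$v$ would decay exponentially. The measure
$\dd\nu=\frac2\pi\sum_k\sqrt k\,v_kT_k(x)\,\dd x/\sqrt{1-x^2}$ on $I$ has mass
zero on each component, and $\nu(T_k)=\sqrt k\,v_k$. From
$-\ln|x-y|=\ln2+\sum_k\frac2kT_k(x)T_k(y)$, we get
\[
-\iint\ln|\zeta(x)-\zeta(y)|\,\dd\nu(x)\dd\nu(y)=2\big(\|v\|^2-\langle v,\re\mathsf K\,v\rangle\big)\le0 .
\]
But a nonzero, compactly supported signed measure of mass zero, whose positive
and negative parts have finite energy, has positive logarithmic energy
\cite[Lemma I.1.8]{ST}.
\end{proof}

\subsection{Complex perturbations}

Let $\mathcal G$ be the Banach space of bounded holomorphic functions on $E_5$
which vanish at the hard edges. For $g\in\mathcal G$ small, we set
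$G^g(x,y)=G(x+g(x),y+g(y))+\ln(1+\partial g(x,y))$. The last term is omitted when
$x$ and $y$ lie in different components.

\begin{lemma}\label{lem:ift}
There is a bounded holomorphic map $\theta\mapsto g_\theta$ from $\Theta_\delta$
to $\mathcal G$, with $g_{\theta_\star}=0$, such that for $g=g_\theta$ the function
\[
\mathcal F(g,\theta)(x)=(V+t)\big(\zeta(x+g(x))\big)-\epsilon_aV_a^0(x)-2\int G^{g}(x,y)\,\dd\mu^\epsilon(y)
\]
is constant on each component of $E_5$, whose label is denoted here by $a$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of bounded holomorphic functions on $E_5$ modulo
locally constant ones. As $|\partial g(x,y)|\le C\|g\|$ for $x\in E_5$ and
$y\in I$, the map $\mathcal F$ is holomorphic near $(0,\theta_\star)$ with values
in $\mathcal H$. By Eqn.~\eqref{eq:transport}, it vanishes at $(0,\theta_\star)$,
and its differential in $g$ at this point is
\[
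g\longmapsto\epsilon_{\star,a}\,\Xi g-2\int g(y)\,\partial_yG(\bullet,y)\,\dd\mu^{\epsilon_\star}(y).
\]
The operator $\Xi$ sends $\sum g_kh_k$ to $\sum g_kT_k$. The substitution
$x=(z+z^{-1})/2$ shows that, on each component, either series is bounded on $E_5$
if and only if $\sum g_kz^k$ is bounded for $|z|<\varrho^5$. Hence $\Xi$ is an
isomorphism from $\mathcal G$ to $\mathcal H$. The second term only involves the
values of $g$ on $I$, so it is compact by Montel's theorem. If $\sum g_kh_k$ is in
the kernel of the differential, Eqn.~\eqref{eq:cheb} shows that the vector
$v_k=\epsilon_{\star,a}\sqrt k\,g_k$ satisfies $v=\mathsf Kv$. As $\mathsf K$ is
symmetric, $\re\mathsf K$ is its hermitian part, and Lemma~\ref{lem:pos} gives
$v=0$. We conclude by the Fredholm alternative and the implicit function theorem.
\end{proof}

We fix a relatively open neighborhood $J$ of $I$ in $B$, and a smooth function
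$\chi:B\to[0,1]$ with compact support in $B\cap E_1$ which equals $1$ on $J$. We
deform the contour by setting $\gamma_\theta(x)=\zeta(x+\chi(x)g_\theta(x))$ on
$B\cap E_1$, and $\gamma_\theta=\gamma$ elsewhere. Let $G_\theta$ be the kernel
associated with $\gamma_\theta$. Since $\gamma$ is bi-Lipschitz, we have
$|G_\theta-G|\le C|\theta-\theta_\star|$ on $B\times B$. On $J\times J$, the
kernel $G_\theta$ equals $G^{g_\theta}$, which is holomorphic and bounded on
$E_4\times E_4$.

The integrand of $Z_{\bN}[V+t]$ along $\gamma_\theta$ is $e^{H_\theta}$, where
\[
H_\theta=\beta{\sum_{i<j}}'\ln|x_i-x_j|+\frac\beta2\sum_{i,j}G_\theta(x_i,x_j)
+\Big(1-\frac\beta2\Big)\sum_iG_\theta(x_i,x_i)-\frac{N\beta}2\sum_i(V+t)(\gamma_\theta(x_i)).
\]
The prime restricts the sum to pairs lying in the same component. For every
$\beta>0$, we have
\begin{equation}\label{eq:deform}
Z_{\bN}[V+t]=\int_{\prod_aB_a^{N_a}}e^{H_\theta}\,\dd x .
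\end{equation}
Indeed, replace $g_\theta$ on $B$ by $u_1\re g_\theta+u_2\,{\rm Im}\,g_\theta$.
The integral is holomorphic for $|u_1|,|u_2|<2$. For real $u_1,u_2$ it equals
$Z_{\bN}[V+t]$, because we have only reparametrized $\cC$. So it is constant, and
we take $(u_1,u_2)=(1,i)$.

We now introduce the number of particles outside $J$, the linear statistics, and
a norm for them:
\[
\cN=\#\{i: x_i\notin J\},\qquad
p_k=\sum_{i}(\chi T_k)(x_i)-N_a\,\mu^0_a(T_k),\qquad
Y=\sum_k\frac{\varrho^{-6k}}k\,p_k^2 .
\]
Note that $|p_k|\le2N\varrho^k$. Let $G^\theta_{jk}$ and $\ell^\theta_k$ be the
Chebyshev coefficients of $G_\theta(x,y)$ and $G_\theta(x,x)$ on $I$. They are
holomorphic in $\theta$, and bounded by $C\varrho^{-4(j+k)}$ and $C\varrho^{-4k}$.
We define
\[
\Psi_\theta=\frac\beta2\sum_{j,k}G^\theta_{jk}\,p_jp_k+\Big(1-\frac\beta2\Big)\sum_k\ell^\theta_k\,p_k
=\sum_{d\ge1}\Psi_\theta^{(d)},
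\]
where $\Psi^{(d)}_\theta$ is the homogeneous part of degree $d$ for the grading
$\deg p_k=k$. Then
\begin{equation}\label{eq:Psi}
|\Psi^{(d)}_\theta|\le Cd^2\varrho^{-d}(1+Y),\qquad
|\Psi_\theta-\Psi_{\theta'}|\le C|\theta-\theta'|(1+Y).
\end{equation}
Take $\epsilon=\bN/N$ and write $\sum_i\delta_{x_i}=N\mu^\epsilon+X$, so that $X$
has mass zero on each component. On $\{\cN=0\}$, Lemma~\ref{lem:ift} cancels the
terms of $H_\theta-H^0$ which are linear in $X$ and proportional to $N$. We are
left with
\begin{equation}\label{eq:H}
H_\theta=H^0+N^2F^{\{-2\}}(\theta)+NF^{\{-1\}}(\theta)+\Psi_\theta\qquad\text{on }\{\cN=0\},
\end{equation}
where the following functions are holomorphic and bounded on $\Theta_\delta$:
\begin{align*}
F^{\{-2\}}&=\frac\beta2\Big[(\mu^\epsilon\otimes\mu^\epsilon)(G_\theta)-\mu^\epsilon\big((V+t)\circ\gamma_\theta\big)
+\sum_a\epsilon_a^2\,\mu_a^0(V_a^0)\Big],\\
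F^{\{-1\}}&=\Big(1-\frac\beta2\Big)\int G_\theta(x,x)\,\dd\mu^\epsilon(x).
\end{align*}

\section{Loop equations and a priori bounds}\label{sec:apriori}

\subsection{Large deviations}

Let $L_N=(L_N^a)_a$ be the normalized empirical measures of the particles in the
components of $B$, and let
\[
\mathsf w(x)=\prod_{i<j}|\gamma(x_i)-\gamma(x_j)|^\beta\prod_ie^{-\frac{N\beta}2\re V(\gamma(x_i))}.
\]
We need two classical estimates \cite{BAG,BG13} in a form which is stable under
perturbations. The proof is given in the Appendix.

\begin{proposition}\label{prop:ld}
Let $\cU$ be a weak neighborhood of $(\mu^0_a)_a$. There exist $\delta,c>0$ with
the following property. Let $N\ge1/\delta$ and $|\bN/N-\epsilon_\star|\le\delta$.
Let $\PP$ have a density proportional to $\mathsf w\,e^\Delta$, where $\Delta$ is
measurable and varies by at most $\delta N$ when a single particle is moved. Then
\[
\PP(L_N\notin\cU)\le e^{-cN^2},\qquad
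\E\big[e^{cN\cN}\mathbf 1_{\cN\ge1}\big]\le e^{-cN}.
\]
\end{proposition}

For $\theta=(t,\bN/N)\in\Theta_\delta$, let $\PP_\theta$ be the probability
measure with density proportional to $|e^{H_\theta}|$. The corresponding $\Delta$
varies by at most $C(N|\theta-\theta_\star|+1)$ when a particle is moved. So
Prop.~\ref{prop:ld} applies to $\PP_\theta$ when $\delta$ is small. It also
applies to each factor of $\PP^0$.

\subsection{Gaussian tails}

For an index $k$ in the component $a$, we set
\[
\cD_k=\frac2{\beta N_a}\sum_i(\chi h_k)(x_i)\,\partial_{x_i},\qquad
\mathcal R_k=\frac2{\beta N_a}\sum_i(\chi h_k)'(x_i)+\cD_k\,\re H_\theta .
\]
The function $\chi h_k$ vanishes at the ends of $B$. Integration by parts thus
gives the loop equation
\begin{equation}\label{eq:loop}
\E_\theta[\cD_kF+F\,\mathcal R_k]=0
\end{equation}
for $F$ bounded with bounded derivatives. On $\{\cN=0\}$, Eqns.~\eqref{eq:cheb}
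and \eqref{eq:H} yield
\begin{equation}\label{eq:R0}
\mathcal R_k=-p_k+\frac{q_k}{N_a}+\Big(\frac2\beta-1\Big)L_N^a(h_k')+\cD_k\,\re\Psi_\theta .
\end{equation}

\begin{lemma}\label{lem:tail}
There exist $\delta,c,C>0$ such that $\E_\theta[e^{cY}]\le C$ and
$\E^0[e^{cY}]\le C$ whenever $\theta=(t,\bN/N)\in\Theta_\delta$.
\end{lemma}

\begin{proof}
Each factor of $\PP^0$ is a particular case of $\PP_\theta$, with $m=1$ and $G=0$,
so it suffices to treat $\PP_\theta$. We write $\Psi=\re\Psi_\theta$.

\emph{Step 1: removing the condition $\cN=0$.} We claim that, for all
configurations,
\begin{equation}\label{eq:R}
\mathcal R_k=-p_k+\frac{q_k}{N_a}+\cD_k\Psi+O\big(\varrho^{2k}(1+\cN)\big).
\end{equation}
This holds when $\cN=0$, by Eqn.~\eqref{eq:R0}. It is therefore enough to check
that each term varies by $O(\varrho^{2k})$ when one particle is moved, and then to
move the $\cN$ outer particles into $J$ one at a time.

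The $C^1$ norm of $\chi h_k$ is $O(k^3\varrho^k)$. The derivatives in $x$ of
$G_\theta(x,y)$, $G_\theta(x,x)$ and $(V+t)(\gamma_\theta(x))$ are bounded for
$x\in{\rm supp}\,\chi$ and $y\in B$. Hence $\mathcal R_k$ is $N^{-1}$ times a sum
over pairs of particles of a kernel bounded by $C\varrho^{2k}$, which gives the
claim for this term. For $p_k$ and $q_k/N_a$, it follows from
$|p_j|\le2N\varrho^j$ and Eqn.~\eqref{eq:q}. Finally
$\cD_k\Psi=\sum_j\partial_{p_j}\Psi\cdot\cD_kp_j$. The first factor is
$O(N\varrho^{-4j})$ and varies by $O(\varrho^{-4j})$. The second factor equals
$\frac2\beta L_N^a(\chi h_k(\chi T_j)')$, so it is $O(\varrho^{2j+2k})$ and varies
by $O(\varrho^{2j+2k}/N)$. This proves Eqn.~\eqref{eq:R}.

\emph{Step 2: choice of weights.} For an integer $k_0$, put
\[
\omega_k=\varrho^{-3\max(k-k_0,0)},\qquad c_k=\omega_k^2/k,\qquad
v_k=\sqrt{c_k}\,p_k,\qquad \tY=\sum_kv_k^2\ge Y .
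\]
The quadratic part of $\sum_kc_kp_k\frac k{2\beta}\partial_{p_k}\Psi$ is
$\sum_{j,k}\frac12\sqrt{jk}\,\re G^\theta_{kj}\,\frac{\omega_k}{\omega_j}v_kv_j$.
As $\omega_k/\omega_j\le\varrho^{3j}$, its matrix tends to $\re\mathsf K$ in
Hilbert--Schmidt norm when $k_0\to\infty$ and $\theta\to\theta_\star$. By
Lemma~\ref{lem:pos}, we can fix $k_0$ and $\delta$ so that this quadratic part is
at most $(1-\kappa)\tY$. Let
\[
\eta=\sup_k\varrho^{-2k}\frac{|p_k|}N+\sup_{j,k}\varrho^{-2j-2k}\Big|\cD_kp_j-\frac k{2\beta}\delta_{jk}\Big| .
\]
This quantity is bounded. By Eqn.~\eqref{eq:cheb}, it is as small as we wish when
$L_N$ lies in a small weak neighborhood $\cU$ of $(\mu_a^0)_a$. The
Cauchy--Schwarz inequality gives $\sum_kc_k|p_k|\varrho^{2k}\le C\tY^{1/2}$ and
$\sum_j\varrho^{2j}|\partial_{p_j}\Psi|\le C(1+\tY^{1/2})$. Therefore
\[
\sum_kc_kp_k\,\cD_k\Psi\le(1-\kappa+C\eta)\,\tY+C\tY^{1/2}.
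\]
For the cubic term, we use Eqn.~\eqref{eq:q} and
$\sqrt{c_k/c_i}\le C\varrho^{-3(k-i)}$ for $i\le k$. On each component, writing
$k=i+j+l$,
\[
\sum_kc_k|p_k||q_k|\le C\sum_{i,j\ge1,\ l\ge0}(l+1)\varrho^{-3(j+l)}|p_j|\,|v_i|\,|v_{i+j+l}|\le C\eta N\,\tY .
\]

\emph{Step 3: summing the loop equations.} We apply Eqn.~\eqref{eq:loop} to
$F=c_kp_ke^{u\tY}$, with $u>0$, and sum over $k$. Since
$|\sum_k\cD_k(c_kp_ke^{u\tY})|\le C(1+u\tY)e^{u\tY}$, the previous bounds give
\[
\kappa\,\E_\theta\big[\tY e^{u\tY}\big]\le
C\,\E_\theta\Big[\big((u+\eta)\tY+1+(1+\cN)\tY^{1/2}\big)e^{u\tY}\Big].
\]
We choose $\cU$ so that $C\eta\le\kappa/4$ on $\cU$, and $u\le\kappa/(4C)$. As
$\tY\le CN^2$, Prop.~\ref{prop:ld} shows that the event $L_N\notin\cU$ contributes
$O(1)$ to the term containing $\eta$ when $u$ is small. We also have
$C(1+\cN)\tY^{1/2}\le\frac\kappa4\tY+C'(1+\cN^2)$. Thus
$\E_\theta[\tY e^{u\tY}]\le\E_\theta[b\,e^{u\tY}]$ with $b=C''(1+\cN^2)$. Now
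$b\,e^{u\tY}\le\frac12\tY e^{u\tY}+b\,e^{2ub}$, so
$\E_\theta[\tY e^{u\tY}]\le2\E_\theta[b\,e^{2ub}]$. Since $\cN^2\le N\cN$, this is
bounded for small $u$ by Prop.~\ref{prop:ld}.
\end{proof}

\subsection{Reduction to the reference ensembles}

\begin{corollary}\label{cor:red}
There exist $\delta,c_0,C>0$ such that, for $|\bN/N-\epsilon_\star|<\delta$, all
$\theta\in\Theta_\delta$ and all $s\in[0,1]$,
\begin{equation}\label{eq:apriori}
\E^0\big[e^{s\,\re\Psi_\theta+c_0Y}\ins\big]\le C .
\end{equation}
Moreover, if $\theta=(t,\bN/N)$,
\begin{equation}\label{eq:red}
Z_{\bN}[V+t]=Z^0_{\bN}\,e^{N^2F^{\{-2\}}(\theta)+NF^{\{-1\}}(\theta)}
\Big(\E^0\big[e^{\Psi_\theta}\ins\big]+O(e^{-cN})\Big).
\end{equation}
\end{corollary}

\begin{proof}
First let $\theta=(t,\bN/N)$. By Eqn.~\eqref{eq:H}, the law $\PP_\theta$
conditioned on $\cN=0$ has density $e^{\re\Psi_\theta}\ins/\mathcal Z$ with respect
to $\PP^0$, for some normalization $\mathcal Z$. Jensen's inequality,
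Eqn.~\eqref{eq:Psi} and Lemma~\ref{lem:tail} give
\[
\mathcal Z^{-1}\ge\E_\theta\big[e^{-\re\Psi_\theta}\,\big|\,\cN=0\big]
\ge e^{-C\,\E_\theta[1+Y\,|\,\cN=0]}\ge c .
\]
So Lemma~\ref{lem:tail} implies Eqn.~\eqref{eq:apriori} for $s=1$ and $s=0$, and
H\"older's inequality gives the intermediate values. The second bound in
Eqn.~\eqref{eq:Psi} extends it to all $\theta\in\Theta_\delta$, after halving
$c_0$ and decreasing $\delta$. Finally, the contribution of $\{\cN\ge1\}$ to
Eqn.~\eqref{eq:deform}, divided by the prefactor in Eqn.~\eqref{eq:red}, has
modulus at most
$\mathcal Z\,\PP_\theta(\cN\ge1)/\PP_\theta(\cN=0)\le Ce^{-cN}$.
\end{proof}

\section{The $1/N$ expansion}\label{sec:exp}

The aim of this section is the following decomposition.

\begin{proposition}\label{prop:dec}
There exist $\delta,C,\Lambda>0$, $\lambda\in\,]0,1[$ and functions
$\phi_D(\hbar,\theta)$, $D\ge0$, with the following properties. We have
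$\phi_0=1$. For $D\ge1$, the function $\phi_D$ is holomorphic and bounded by
$C\lambda^D$ on $\{|\hbar|<1/(\Lambda D)\}\times\Theta_\delta$. For
$\theta=(t,\bN/N)\in\Theta_\delta$,
\begin{equation}\label{eq:dec}
\E^0\big[e^{\Psi_\theta}\ins\big]=\sum_{D\le N/(2\Lambda)}\phi_D(1/N,\theta)+O(e^{-cN}).
\end{equation}
Moreover, $a_\star:=\sum_D\phi_D(0,\theta_\star)$ is nonzero.
\end{proposition}

\subsection{Polynomial observables at complex $N$}

We consider polynomials in indeterminates $p_k$ of degree $k$. Given $A\ge1$, we
use the weighted $\ell^1$ norm on the coefficients in which the monomials have
norm
\[
\|p_{k_1}\cdots p_{k_n}\|=2^{k_1+\dots+k_n}A^n\sqrt{n!}\,.
\]
We write $P(X)$ for the value of $P$ at $p_k=X(T_k)$, without the cutoff $\chi$.
On $\{\cN=0\}$, this agrees with the previous meaning of $p_k$.

\begin{lemma}\label{lem:poly}
There exist $A,c_2>0$ and, for $\max_a|\hbar_a|\le c_2/D$, a linear form
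$\cL_{\hbar_1,\dots,\hbar_m}$ on the polynomials of degree at most $D$, with the
following properties. It is holomorphic in the $\hbar_a$, its value on a given
polynomial does not depend on $D$, and $|\cL[P]|\le\|P\|$. If $\hbar_a=1/N_a$ for
all $a$, then $\cL[P]=\E^0[P(X)]$. If $\hbar_a=0$ for all $a$, then $\cL$ is the
expectation for independent Gaussian variables $p_k$ of variance $k/(2\beta)$.
\end{lemma}

\begin{proof}
It suffices to treat $m=1$, and then to take the tensor product. Write a monomial
with $n\ge1$ factors and degree at most $D$ as $p_kF$, where $k$ is the smallest
index, so that $k\le D/n$. Integration by parts along $h_k$, as in
Eqns.~\eqref{eq:loop} and \eqref{eq:R0}, gives
$\E^0[p_kF]=\E^0[\mathcal M_{1/N}(p_kF)]$, where
\[
\mathcal M_\hbar(p_kF)=\Big[\hbar q_k+\Big(\frac2\beta-1\Big)\big(\mu^0(h_k')+\hbar X(h_k')\big)\Big]F
+\frac k{2\beta}\,\partial_{p_k}F+\frac{2\hbar}\beta\sum_jX(h_kT_j')\,\partial_{p_j}F .
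\]
Here $X(f)$ stands for $\sum_{i\ge1}f_ip_i$ when $f=\sum_if_iT_i$. As
$\deg h_k\le k+1$, the degree does not increase.

The norm $|f|=\sum_i|f_i|2^i$ is submultiplicative, and $|U_{k-1}|\le2^{k+1}$.
Hence $|h_k|\le C2^k$, $|h_k'|\le Ck2^k$ and $|T_j'|\le Cj2^j$. We also have
$|\mu^0(h_k')|\le Ck^3$, and $\sum_{i,j}|q_{k;ij}|2^{i+j}\le Ck2^k$ by
Eqn.~\eqref{eq:q}. The norms of the five terms of $\mathcal M_\hbar(p_kF)$,
divided by $\|p_kF\|$, are therefore at most a constant independent of $A$ times
\[
|\hbar|kA\sqrt{n+1},\qquad\frac1{A\sqrt n},\qquad|\hbar|k,\qquad\frac1{A^2},\qquad\frac{|\hbar|D}{A\sqrt n}.
\]
Since $k\sqrt{n+1}\le2D$, we can choose first $A$ and then $c_2$ so that
$\|\mathcal M_\hbar(p_kF)\|\le\frac12\|p_kF\|$ for $|\hbar|\le c_2/D$. The finite
linear system $\cL[1]=1$, $\cL[p_kF]=\cL[\mathcal M_\hbar(p_kF)]$ is then a
contraction for the dual norm. It has a unique solution, which is holomorphic in
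$\hbar$ and has norm at most $1$. The other assertions follow from uniqueness. At
$\hbar=0$, the system is Gaussian integration by parts, with means
$(\frac2\beta-1)\mu^0(h_k')$.
\end{proof}

\subsection{Decomposition of the Boltzmann weight}\label{sec:PD}

The statistic $\Psi_\theta$ is not small, so we cannot use the Taylor series of
the exponential. We resum it with a conformal map. Let $O$ be the set of complex
numbers at distance less than $\eta_0$ from $[0,1]$. By Eqn.~\eqref{eq:Psi}, we can
fix $\eta_0$ so that for each $s\in O$ there is $s'\in[0,1]$ with
\begin{equation}\label{eq:O}
\re(s\Psi_\theta)\le s'\,\re\Psi_\theta+\tfrac{c_0}4(1+Y).
\end{equation}
Let $f$ be a conformal map from the unit disk onto $O$ with $f(0)=0$, and let
$w_0=f^{-1}(1)$. The function $s(w)=f(w_0w)$ satisfies $s(0)=0$ and $s(1)=1$. It
is holomorphic with values in $O$ near a disk $|w|\le r$, where $1<r<\varrho$. We
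define polynomials $P_D$, holomorphic in $\theta$, by
\[
\Psi_\theta(w)=s(w)\sum_{d\le d_0}\Psi_\theta^{(d)}+\sum_{d>d_0}w^d\,\Psi^{(d)}_\theta,\qquad
e^{\Psi_\theta(w)}=\sum_{D\ge0}w^DP_D .
\]
By Eqn.~\eqref{eq:Psi}, we can fix $d_0$ so that
$|\Psi_\theta(w)-s(w)\Psi_\theta|\le\frac{c_0}4(1+Y)$ for $|w|\le r$. Then
$\E^0[|e^{\Psi_\theta(w)}|\ins]\le C$ on this disk, by Eqns.~\eqref{eq:apriori}
and \eqref{eq:O}. Cauchy's formula gives
\begin{equation}\label{eq:PD}
e^{\Psi_\theta}=\sum_{D\ge0}P_D,\qquad P_0=1,\qquad \deg P_D\le d_0D,\qquad
\E^0\big[|P_D|\ins\big]\le Cr^{-D}.
\end{equation}

We also need a rough bound on the coefficients of $P_D$. Let $\nu(w)$ be the sum,
over the monomials of $\Psi_\theta(w)$, of the modulus of the coefficient
multiplied by $2^{\deg}A^2$. There is $w_1>0$, independent of $\theta$, such that
$\nu(w)\le1/4$ for $|w|\le w_1$. For such $w$, we have
$\|\Psi_\theta(w)^n\|\le4^{-n}\sqrt{(2n)!}\le2^{-n}n!$, hence
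$\|e^{\Psi_\theta(w)}\|\le2$ and $\|P_D\|\le2w_1^{-D}$. Using
$(n+n')!\le2^{n+n'}n!\,n'!$, we obtain a constant $C_1$ such that
\begin{equation}\label{eq:rough}
\|P_D\|\le C_1^D,\qquad\|P_D\overline{P_D}\|\le C_1^{2D}.
\end{equation}

Set $\Lambda_0=2d_0/c_2$. By Lemma~\ref{lem:poly}, the function
\[
f_D(n_1,\dots,n_m)=\cL_{1/n_1,\dots,1/n_m}[P_D]
\]
is holomorphic and bounded by $C_1^D$ in the domain $\min_a|n_a|>\Lambda_0D$,
including at infinity. At an integer point $\bN$ of this domain with
$|\bN/N-\epsilon_\star|<\delta$, the Cauchy--Schwarz inequality gives
\[
\big|f_D(\bN)-\E^0[P_D\ins]\big|\le\E^0\big[|P_D(X)|^2\big]^{1/2}\,\PP^0(\cN\ge1)^{1/2}\le C\,C_1^De^{-cN}.
\]
So, if $\Lambda$ is large and $N\ge\Lambda D$,
\begin{equation}\label{eq:int}
\big|f_D(\bN)-\E^0[P_D\ins]\big|\le Ce^{-cN}r^{-D},\qquad |f_D(\bN)|\le Cr^{-D}.
\end{equation}
We define $\phi_D(\hbar,\theta)=\cL_{\hbar/\epsilon_1,\dots,\hbar/\epsilon_m}[P_D]$.
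Eqn.~\eqref{eq:dec} follows from Eqns.~\eqref{eq:PD} and \eqref{eq:int}, for any
sufficiently large $\Lambda$ and with $c$ depending on $\Lambda$.

\subsection{Interpolation in $N$}

We now extend the second bound in Eqn.~\eqref{eq:int} from integer to complex
values of $N$.

\begin{lemma}\label{lem:lag}
Let $x\in\mathbb R$, let $D\ge1$ be an integer, and let $f$ be holomorphic and
bounded by $M$ in the disk $|z-x|<D+R$. Then
\[
|f(x)|\le2D\max_{n\in\mathbb Z,\ |n-x|\le D}|f(n)|+M\,(D/R)^{2D}.
\]
\end{lemma}

\begin{proof}
We use Lagrange interpolation at the $2D$ consecutive integers closest to $x$. By
Cauchy's estimate on $f^{(2D)}$, the error is at most $D^{2D}M/R^{2D}$. The $l$-th
closest node is at distance at most $l/2$ from $x$. A product of $2D-1$ of these
distances is thus at most $(2D)!/2^{2D-1}$. So the moduli of the Lagrange
polynomials at $x$ have sum at most
$\frac{(2D)!}{2^{2D-1}}\sum_{j=0}^{2D-1}\frac1{j!\,(2D-1-j)!}=2D$.
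\end{proof}

Take $R=\Lambda_1D$ with $\Lambda_1^2=C_1r$, so that $C_1^D(D/R)^{2D}=r^{-D}$. Let
$\epsilon$ be real with $|\epsilon-\epsilon_\star|\le\delta/2$, and let
$x\ge\Lambda D$. If $\Lambda$ is large, the polydisk of center $x\epsilon$ and
radius $D+R$ lies in the domain of $f_D$. Moreover, Eqn.~\eqref{eq:int} holds at
all the integer points within distance $D$ of $x\epsilon$, with the same $\theta$.
Applying Lemma~\ref{lem:lag} in each of the $m$ variables, we find
$|f_D(x\epsilon)|\le C(2D)^mr^{-D}$. So there is $\lambda_1<1$ such that
\[
|\phi_D(\hbar,t,\epsilon)|\le C\lambda_1^D\qquad
\text{for }0\le\hbar\le\frac1{\Lambda D}\text{ and }\epsilon\text{ real with }|\epsilon-\epsilon_\star|\le\frac\delta2 .
\]
For fixed $t$, we regard $\phi_D$ as a function of $z_0=\Lambda D\hbar$ and of
$z_a=2m(\epsilon_a-\epsilon_{\star,a})/\delta$ for $1\le a<m$. It is holomorphic
and bounded by $C_1^D$ on the unit polydisk, and it is bounded by $C\lambda_1^D$
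on $[0,1]^m$. In the unit disk slit along $[0,1]$, the harmonic measure of the
circle seen from $z$ tends to zero as $z\to0$. Fix $\lambda\in\,]\lambda_1,1[$.
The two-constants theorem, applied in each variable in turn, gives
$|\phi_D|\le C\lambda^D$ on a polydisk whose radius does not depend on $D$ or $t$.
After increasing $\Lambda$ and decreasing $\delta$, this is the bound stated in
Prop.~\ref{prop:dec}.

\subsection{The leading order does not vanish}

Take $\theta=\theta_\star$ and let $N\to\infty$ with $\bN/N\to\epsilon_\star$. By
Eqn.~\eqref{eq:PD} and dominated convergence,
$\E^0[e^{\Psi_\theta}\ins]\to a_\star$. By Lemma~\ref{lem:poly} and the method of
moments, the $p_k$ converge jointly in law to independent, nondegenerate Gaussian
variables.

Let $\Psi^{\le d}=\sum_{d'\le d}\Psi_\theta^{(d')}$, and let $s\in O$. For $d$
large, Eqns.~\eqref{eq:Psi}, \eqref{eq:apriori} and \eqref{eq:O} show that
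$e^{s\Psi^{\le d}}\ins$ is bounded in $L^{p}(\PP^0)$ for some $p>1$. They also
show that $\E^0[|e^{s\Psi_\theta}-e^{s\Psi^{\le d}}|\ins]\to0$ as $d\to\infty$,
uniformly in $N$ and $s$. Thus $\E^0[e^{s\Psi^{\le d}}\ins]$ has a limit $a_d(s)$,
and the holomorphic functions $a_d$ converge uniformly on $O$ to a function $a$
with $a(0)=1$ and $a(1)=a_\star$.

Each $a_d(s)$ is an absolutely convergent integral, in finite dimension, of the
exponential of a complex quadratic polynomial. Such an integral is the inverse
square root of a determinant times an exponential, so it is nonzero. By Hurwitz's
theorem, $a$ has no zero in $O$. Hence $a_\star\ne0$, and Prop.~\ref{prop:dec} is
proved. \hfill$\diamond$

\section{Proof of the main results}\label{sec:final}

\subsection{Expansion of the free energy}

Let $\Sigma_D=\sum_{D'\le D}\phi_{D'}$. Cauchy's estimate gives
$|\phi_D(\hbar,\theta)-\phi_D(0,\theta_\star)|\le
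C\lambda^D(D|\hbar|+|\theta-\theta_\star|)$ on a slightly smaller domain. After
increasing $\Lambda$ and decreasing $\delta$, we can therefore find $D_0\ge1$ such
that $|\Sigma_D-a_\star|\le|a_\star|/2$ for $D\ge D_0$, $|\hbar|<1/(\Lambda D)$ and
$\theta\in\Theta_\delta$. We fix a logarithm on the disk $|z-a_\star|<|a_\star|$,
and we set $\psi_{D_0}=\ln\Sigma_{D_0}$ and
$\psi_D=\ln\Sigma_D-\ln\Sigma_{D-1}$ for $D>D_0$. Then $|\psi_D|\le C\lambda^D$ for
$|\hbar|<1/(\Lambda D)$. By Eqns.~\eqref{eq:red} and \eqref{eq:dec},
\[
Z_{\bN}[V+t]=Z_{\bN}^0\exp\Big(N^2F^{\{-2\}}+NF^{\{-1\}}
+\sum_{D_0\le D\le N/(2\Lambda)}\psi_D(1/N,\theta)+O(e^{-cN})\Big),
\]
and the exponent is holomorphic in $t$.

Write $\psi_D=\sum_k\psi_{D,k}\hbar^k$, so that
$|\psi_{D,k}|\le C\lambda^D(\Lambda D)^k$. For $k\ge0$, we define
$F^{\{k\}}=\sum_D\psi_{D,k}$. As $\sum_D\lambda^DD^k\le C^{k+1}k!$, this function
is holomorphic and obeys the announced bound. Let $K\ge0$. We have
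\begin{align*}
\Big|\psi_D(1/N,\theta)-\sum_{k<K}\psi_{D,k}N^{-k}\Big|&\le2C\lambda^D\Big(\frac{\Lambda D}N\Big)^K
&&\text{if }D\le\frac N{2\Lambda},\\
\Big|\sum_{k<K}\psi_{D,k}N^{-k}\Big|&\le2C\lambda^D\Big(\frac{2\Lambda D}N\Big)^K
&&\text{if }D>\frac N{2\Lambda}.
\end{align*}
Summing over $D$ and using $e^{-cN}\le K!\,(cN)^{-K}$, we get
$|R_{\bN,K}|\le C^{K+1}K!\,N^{-K}$. The cases $K=-1$ and $K=-2$ follow, because
$F^{\{-1\}}$ and $F^{\{-2\}}$ are bounded. With the constant $C$ of the theorem and
$K+2=\lfloor N/(eC)\rfloor$, the bound on the remainder is at most
$CN^2e^{-(K+2)}$. This proves Theorem~\ref{th:Z}. \hfill$\diamond$

\subsection{Expansion of the correlators}

We choose $\Omega$ within distance $d/2$ of the support. The functions
$t_i=1/(\xi_i-\bullet)$ then satisfy $\|t_i\|\le2/d$. Denoting by $\nabla$ the
differential in $t$ at $t=0$, we have
$W_n=(-\frac2{\beta N})^n\,\nabla^n\ln Z_{\bN}(t_1,\dots,t_n)$, and we put
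\[
W_n^{\{k\}}=\Big(-\frac2\beta\Big)^n\nabla^nF^{\{k-n\}}(t_1,\dots,t_n).
\]
The remainder in Theorem~\ref{th:W} is
$(-\frac2{\beta N})^n\nabla^nR_{\bN,K-n}(t_1,\dots,t_n)$. We apply Cauchy's
estimate to $R_{\bN,K-n}(\sum_iu_it_i)$ on the polydisk $|u_i|<\delta d/(2n)$. This
bounds the remainder by
\[
\Big(\frac{4n}{\beta\delta d\,N}\Big)^n\,C^{K-n+3}\,\frac{(K-n+2)!}{N^{K-n}} .
\]
Theorem~\ref{th:W} follows from $n^n\le e^nn!$ and $n\le K+2$. \hfill$\diamond$

\subsection{Free filling fractions}

In the setting of Corollary~\ref{cor:multi}, the contour $\bigcup_a\cC_a$
satisfies Hyp.~\ref{hyp}. The proof of Prop.~\ref{prop:ld} does not use that the
support is connected. It only requires the equilibrium measure to have a density
with finite entropy and a continuous logarithmic potential. So it applies to the
unconstrained model on $[b_-,b_+]$. Outside an event of probability $O(e^{-cN})$,
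all the particles lie in $\bigcup_a\cC_a$ and their numbers satisfy
$|\bN/N-\epsilon_\star|<\delta$. Hence
\[
Z_N=\big(1+O(e^{-cN})\big)\sum_{|\bN/N-\epsilon_\star|<\delta}\frac{N!}{\prod_aN_a!}\,Z_{\bN}[V].
\]
The terms are positive, and Theorem~\ref{th:Z} gives each of them with a uniform
relative error $O(e^{-cN})$. This proves Corollary~\ref{cor:multi}.
\hfill$\diamond$

\subsection{Optimality}

We prove Prop.~\ref{prop:opt}. For $(ii)$, the two free energies differ by
$-\ln(1-\pi_N)$, where $\pi_N$ is the probability that the largest particle
exceeds $b'$. It is exponentially small by Prop.~\ref{prop:ld}, so the coefficients
agree. By \cite[Proposition 2.1]{BG13}, the largest particle satisfies a large
deviation principle at speed $N$, whose rate function
$\beta(\mathcal J-\min\mathcal J)$ is finite on $]\alpha_+,b_+[$. Thus
$\pi_N\ge e^{-CN}$.

For $(i)$, an affine change of variable reduces to the support $[-1,1]$. For $t$
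small and $k\ge0$, Eqn.~\eqref{eq:red} shows that $F^{\{k\}}$ does not depend on the
contour away from the support, so we may assume that $\cC$ is compact. The
potentials $V_s=sV+(1-s)V^0$, with $V^0=2x^2$ and $s\in[0,1]$, belong to
$\mathcal T$. They satisfy Hyp.~\ref{hyp}, because $\mu_{\rm eq}$, $\mathcal J$ and
$S$ are affine in $s$. Theorem~\ref{th:Z} provides a ball of $\mathcal T$ around
each $V_s$. The differentials $\nabla F^{\{k\}}$, now taken at any point of these
balls, agree on the overlaps, since they are the coefficients of the expansion of
$\nabla Z_N/Z_N$.

We call a potential tame if $(\|\nabla F^{\{k\}}\|/k!)^{1/k}\to0$ uniformly in a
neighborhood of it. These quantities are bounded on each of our balls, once the
radius is halved. By the two-constants theorem on complex lines, if one point of
such a ball is tame, then all its points are tame. If $(i)$ were false, $V$ would
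be tame, and then so would $V^0$.

Consider the Gaussian ensemble and the power sums $m_l=\sum_ix_i^l$. Integration
by parts along $x^{l-1}$ expresses $N\,\E^0[m_lF]$, for $F$ a product of power sums,
in terms of products whose degree is lower by $2$. The coefficients are independent
of $N$, apart from $m_0=N$. So $N^p\,\E^0[m_{2p}]$ is a polynomial in $N$, for all
$N\ge1$. For fixed $p$, the restriction to $\cC$ changes $\E^0[m_{2p}]$ by an
exponentially small amount. Comparing with Theorem~\ref{th:Z}, we obtain the exact
identity
\[
N\,\E^0[m_{2p}]=-\frac2\beta\sum_{k=-2}^{p-1}N^{-k}\,\nabla F^{\{k\}}(x^{2p}),
\]
where the differentials are taken at $V^0$. At $N=1$, the left-hand side is
$(2p-1)!!\,(2\beta)^{-p}\ge p!\,(2\beta)^{-p}$. We have $\|x^{2p}\|\le R^{p}$ for
some $R$. If $V^0$ were tame, the right-hand side would be at most
$C_\eta R^{p}(p+2)\max(1,\eta^pp!)$ for every $\eta>0$. This is a contradiction
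when $\eta R<1/(2\beta)$ and $p\to\infty$. \hfill$\diamond$

\appendix
\section{Proof of Proposition~\ref{prop:ld}}

We write $v=\re V\circ\gamma$ and $\langle x\rangle=2+|x|$. By confinement, after
adding a constant to $V$, we may assume that $v\ge0$ and that, for some
$\kappa_0>0$,
\[
f(x,y):=\frac{v(x)+v(y)}2-\ln|\gamma(x)-\gamma(y)|\ge\kappa_0\big(\ln\langle x\rangle+\ln\langle y\rangle\big).
\]

\subsection{The empirical measure}

We have
$\mathsf w=\exp\big(-\frac\beta2\sum_{i\ne j}f(x_i,x_j)-\frac\beta2\sum_iv(x_i)\big)$.
Let $\mathcal E_\star=\mathcal E[\mu_{\rm eq}]$. Jensen's inequality with respect to
$\bigotimes_a(\mu_a^0)^{\otimes N_a}$ gives
\[
\int\mathsf w\,\dd x\ge e^{-\frac\beta2N^2(\mathcal E_\star+C\delta)}.
\]
For $L=(L^a)_a$, let
$\mathcal E_M(L)=\sum_{a,b}\epsilon_{\star,a}\epsilon_{\star,b}\,(L^a\otimes L^b)(\min(f,M))$.
We may assume that $\cU$ is open. There exist $M$ and $\kappa_1>0$ such that
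$\mathcal E_M\ge\mathcal E_\star+2\kappa_1$ outside $\cU$. Otherwise we could find
$L_M\notin\cU$ with $\limsup_M\mathcal E_M(L_M)\le\mathcal E_\star$. This sequence
would be tight by the lower bound on $f$, and any limit point would be a minimizer
lying outside $\cU$.

Choose $\vartheta>0$ such that
$(1-\vartheta)(\mathcal E_\star+2\kappa_1)\ge\mathcal E_\star+\kappa_1$. We bound
$(1-\vartheta)f$ from below by its truncation, and $\vartheta f$ by the logarithms.
When $L_N\notin\cU$, we get
\[
\sum_{i\ne j}f(x_i,x_j)\ge N^2(\mathcal E_\star+\kappa_1-C\delta)+2\vartheta\kappa_0(N-1)\sum_i\ln\langle x_i\rangle .
\]
The last term ensures integrability, and the oscillation of $\Delta$ is at most
$\delta N^2$. Hence
$\PP(L_N\notin\cU)\le e^{-(\frac\beta2\kappa_1-C\delta)N^2}$, which is the first
estimate.

\subsection{Particles away from the support}

Let $k(x,y)=\ln(|\gamma(x)-\gamma(y)|/\langle y\rangle)$. Given the other
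particles, the density of a particle $x_i\in B_a$ is proportional to
$e^{-\beta N\mathcal I(x)}$ up to a factor in $[1,e^{\delta N}]$, where
\[
\mathcal I(x)=\frac{v(x)}2-\frac1N\sum_{j\ne i}k(x,x_j).
\]
Let $\mathcal I_\star$ be the same expression with the sum replaced by the integral
against $\mu^{\epsilon_\star}$. It differs from $\mathcal J\circ\gamma$ by a
constant. So it equals a constant $\mathcal I_a$ on $[-1,1]$, and it is at least
$\mathcal I_a+4\kappa_2$ on $B_a\setminus J$ for some $\kappa_2>0$.

By confinement, $\mathcal I(x)\ge c\ln\langle x\rangle-C$ for all configurations.
For $x$ in a compact set, the functions $\max(k(x,\bullet),-M)$ are uniformly
bounded and equicontinuous. By Dini's theorem, their integrals against
$\mu^{\epsilon_\star}$ converge uniformly in $x$ as $M\to\infty$. Thus
$\mathcal I\ge\mathcal I_\star-\kappa_2$ on this compact set, provided $\delta$ is
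small and $L_N$ lies in a small enough neighborhood $\cU'$ of $(\mu_a^0)_a$.
Besides, $y\mapsto\int k(x,y)\,\dd\mu^0_a(x)$ is bounded and continuous. After
shrinking $\cU'$ and $\delta$, we therefore have, for $L_N\in\cU'$,
\[
\mathcal I(x)\ge\mathcal I_a+2\kappa_2+c\ln\langle x\rangle\quad\text{on }B_a\setminus J,
\qquad\mu_a^0(\mathcal I)\le\mathcal I_a+\kappa_2 .
\]
These two inequalities only involve the other particles. When they hold, Jensen's
inequality with respect to $\mu_a^0$ bounds the normalization from below by
$c\,e^{-\beta N(\mathcal I_a+\kappa_2)}$. The conditional probability that
$x_i\notin J$ is then at most $Ce^{(\delta-\beta\kappa_2)N}$. Summing over $i$ and
using the first estimate for $\cU'$, we obtain $\delta_0,c'>0$ such that
$\PP(\cN\ge1)\le e^{-c'N}$ whenever $\delta\le\delta_0$.

Finally, let $\delta,c\le\delta_0/2$. The previous bound applies to the measure
$\widetilde\PP$ obtained by replacing $\Delta$ with $\Delta+cN\cN$. Hence
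\[
\E\big[e^{cN\cN}\mathbf 1_{\cN\ge1}\big]
=\PP(\cN=0)\,\frac{\widetilde\PP(\cN\ge1)}{\widetilde\PP(\cN=0)}\le2e^{-c'N},
\]
which gives the second estimate. \hfill$\diamond$

\begin{thebibliography}{CGTV}
\small
\bibitem[APS]{APS} S.~Albeverio, L.~Pastur and M.~Shcherbina, \emph{On the $1/n$
expansion for some unitary invariant ensembles of random matrices}, Commun. Math.
Phys. 224 (2001).
\bibitem[BAG]{BAG} G.~Ben Arous and A.~Guionnet, \emph{Large deviations for
Wigner's law and Voiculescu's non-commutative entropy}, Probab. Theory Related
Fields 108 (1997).
\bibitem[BEG]{BEG} G.~Borot, B.~Eynard and A.~Giacchetto, \emph{The factorial
growth of topological recursion}, arXiv:2409.17838.
\bibitem[BFG]{BFG} F.~Bekerman, A.~Figalli and A.~Guionnet, \emph{Transport maps
for $\beta$-matrix models and universality}, Commun. Math. Phys. 338 (2015).
\bibitem[BG13]{BG13} G.~Borot and A.~Guionnet, \emph{Asymptotic expansion of
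$\beta$ matrix models in the one-cut regime}, Commun. Math. Phys. 317 (2013),
arXiv:1107.1167.
\bibitem[BG24]{BG24} G.~Borot and A.~Guionnet, \emph{Asymptotic expansion of
$\beta$ matrix models in the multi-cut regime}, Forum Math. Sigma 12 (2024), e13.
\bibitem[BGK]{BGK} G.~Borot, A.~Guionnet and K.~K.~Kozlowski, \emph{Large-$N$
asymptotic expansion for mean field models with Coulomb gas interaction},
arXiv:1312.6664.
\bibitem[BMP]{BMP} P.~Bourgade, K.~Mody and M.~Pain, \emph{Optimal local law and
central limit theorem for $\beta$-ensembles}, Commun. Math. Phys. 390 (2022).
\bibitem[CE]{CE} L.~Chekhov and B.~Eynard, \emph{Matrix eigenvalue model: Feynman
graph technique for all genera}, JHEP 12 (2006), 026.
\bibitem[CGTV]{CGTV} C.-F.~Chen, J.~Garza-Vargas, J.~A.~Tropp and R.~van Handel,
\emph{A new approach to strong convergence}, arXiv:2405.16026.
\bibitem[CGV]{CGV} C.-F.~Chen, J.~Garza-Vargas and R.~van Handel, \emph{A new
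approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.
\bibitem[CN]{CN} B.~Collins and M.~Nagatsu, \emph{Smooth multi-trace statistics of
classical ensembles: large $N$ expansions, cumulants, and matrix integrals},
arXiv:2602.04614.
\bibitem[EM]{EM} N.~M.~Ercolani and K.~D.~T.-R.~McLaughlin, \emph{Asymptotics of
the partition function for random matrices via Riemann--Hilbert techniques and
applications to graphical enumeration}, Int. Math. Res. Not. (2003).
\bibitem[GKL]{GKL} A.~Guionnet, K.~K.~Kozlowski and A.~Little, \emph{Asymptotic
expansion of the partition function for $\beta$-ensembles with complex
potentials}, arXiv:2411.10610.
\bibitem[Joh]{Joh} K.~Johansson, \emph{On fluctuations of eigenvalues of random
Hermitian matrices}, Duke Math. J. 91 (1998).
\bibitem[Shc13]{Shc13} M.~Shcherbina, \emph{Fluctuations of linear eigenvalue
statistics of $\beta$ matrix models in the multi-cut regime}, arXiv:1205.7062.
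\bibitem[Shc14]{Shc14} M.~Shcherbina, \emph{Change of variables as a method to
study general $\beta$-models: bulk universality}, arXiv:1310.7835.
\bibitem[ST]{ST} E.~B.~Saff and V.~Totik, \emph{Logarithmic potentials with
external fields}, Springer, 1997.
\end{thebibliography}

\end{document}
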